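\documentclass[11pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{enumerate}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\I}{{\mathcal{I}}}
\renewcommand{\O}{{\mathcal{O}}}
\newcommand{\T}{{\mathcal{T}}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\N}{{\mathcal{N}}}
\newcommand{\q}{{\mathfrak{q}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\GG}{{\mathbb{G}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\Sp}{{\mathbb{S}^{10}}}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}

\title{Fano manifolds of coindex four and dimension at least nine}
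\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complex Fano manifolds of dimension $n\geq 9$ and index $n-3$
whose fundamental divisor is very ample. Besides the complete intersections
there are five types, all of dimension nine or ten.
\end{abstract}

\maketitle

\section*{Introduction}
The \emph{index} of a complex Fano manifold $X$ of dimension $n$ is the largest integer $i$
such that $-K_X=iH$ for some divisor $H$, called the \emph{fundamental divisor}.
The \emph{coindex} is $n+1-i$.
The manifolds of coindex at most one were determined by Kobayashi and Ochiai \cite{KO},
those of coindex two by Fujita \cite{Fuj}, and those of coindex three by Mukai \cite{Muk}
(see also \cite{Mel}). In coindex four the threefold sections are Calabi--Yau, and there is
no list of such threefolds from which to start. Earlier work on this case concerns mainly
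the manifolds of Picard number at least two \cite{Wis,CO}, the members of $|H|$ \cite{Flo},
and the construction of examples \cite{Kuc}.

If $H$ is very ample and $i\geq (n+3)/2$, then $X$ is called a prime Fano manifold
\emph{of high index}. Ionescu and Russo studied these manifolds through their lines, and
singled out the Fano case of Hartshorne's conjecture on complete intersections;
see \cite{IR,Rus}. Such a manifold is known to be a complete intersection under suitable
extra assumptions on its equations \cite{IR}, its codimension \cite{BC}, or its degree \cite{Fed}.

Here we classify the prime Fano manifolds of high index in coindex four,
the first case beyond Mukai's theorem. The condition on the index then reads $n\geq9$.
We write $\GG(k,r)$ for the Grassmannian of $k$-planes in $\PP^r$, and
$C\Sp\subset\PP^{16}$ for the cone over the spinor variety $\Sp\subset\PP^{15}$.

\begin{theorem}\label{thm main}
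Let $X$ be a complex projective manifold of dimension $n\geq 9$ with $-K_X=(n-3)H$ and $H$ very ample.
Then $X$, embedded by $|H|$, is one of the following:
\begin{itemize}
\item a complete intersection of type $(5)$, $(2,4)$, $(3,3)$, $(2,2,3)$, or $(2,2,2,2)$;
\item the intersection of $C\Sp$ with a $\PP^{n+6}$ and a quadric, where $n\in\{9,10\}$;
\item $\GG(1,6)\subset\PP^{20}$, a hyperplane section of it, or $\GG(2,5)\subset\PP^{19}$.
\end{itemize}
All these ten types occur (see Table~\ref{table main}).
\end{theorem}

We assume very ampleness throughout, and we do not classify the manifolds of dimension $n\leq 8$,
where other types appear (see Remark~\ref{rem eight}). The first of the following two consequences,
however, holds in every dimension.

\begin{corollary}\label{cor main}
\begin{enumerate}
\item\label{cor H} Hartshorne's conjecture holds in coindex four: a nondegenerate manifold
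$X\subset\PP^{n+c}$ of dimension $n\geq 2c+1$ with $\omega_X\simeq\O_X(3-n)$ is a complete intersection.
\item\label{cor ext} If a smooth threefold with trivial canonical bundle is a transversal linear section
of a projective manifold of dimension at least $11$, then it is a complete intersection.
\end{enumerate}
\end{corollary}

As in \cite{Hwa,IR}, we work with the variety $L\subset\PP^{n-1}$ of lines through a general point of $X$.
Section~\ref{sec general} collects its properties; in particular, with one exception, $L$ lies on at least
$\operatorname{codim}X$ independent quadrics.
In Section~\ref{sec six} we use Castelnuovo theory and adjunction to find the possible $L$ when there are six such quadrics.
Section~\ref{sec small} treats the codimensions up to five.
Two possibilities for $L$ then remain that are not covered by the recognition theorems of \cite{Mok,HL}.
For these we show in Section~\ref{sec deg} that $X$ is a deformation of the image of a
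quadratic birational transformation of $\PP^n$ with base locus $L$, and we determine all such deformations.
The proofs are completed in Section~\ref{sec proof}.

\section{General results on Fano manifolds of coindex four}\label{sec general}

Let $X\subset\PP^{n+c}$ be a smooth, irreducible, nondegenerate and linearly normal complex variety
of dimension $n\geq4$ and degree $d$, with $-K_X=(n-3)H$, where $H$ is the hyperplane class.
We put $R=\bigoplus_k R_k$, where $R_k=H^0(X,kH)$.

\begin{lemma}\label{lem numerical}
The ring $R$ is Cohen--Macaulay, and $d\geq 3c+2$. If $Y$ is a general threefold section of $X$, then
\begin{equation}\label{eq RR}
c_2(Y)\cdot H=12(c+4)-2d.
\end{equation}
Moreover, setting $\delta=\binom{c+1}{2}+2c+2-d$, we have
\begin{equation}\label{eq forms}
h^0(\I_X(2))\geq\delta,\qquad h^0(\I_X(3))\geq \delta\,(n+1)+\binom{c+2}{3}-c.
\end{equation}
\end{lemma}
\begin{proof}
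Kodaira vanishing gives $H^j(X,kH)=0$ for $0<j<n$ and all $k$. Hence $R$ is Gorenstein, and the numerator
of its Hilbert series is symmetric of degree four:
\[
\sum_k (\dim R_k)\,z^k=\frac{1+cz+(d-2c-2)z^2+cz^3+z^4}{(1-z)^{n+1}}.
\]
Comparing with the series $(1-z)^{-n-c-1}$ of the polynomial ring, we get \eqref{eq forms}.
Formula \eqref{eq RR} is Riemann--Roch on $Y$, since $K_Y=0$ and $\chi(Y,H)=c+4$.
A general surface section is canonically embedded, with $p_g=c+3$ and $K^2=d$.
So Castelnuovo's inequality $K^2\geq 3p_g-7$ (see \cite[\S5]{Bea}) gives $d\geq 3c+2$.
\end{proof}

In the rest of this section we assume $n\geq 9$. We fix a general point $x\in X$ and put $T=T_xX$.
Let $L\subset\PP(T)=\PP^{n-1}$ be the scheme of lines of $X$ through $x$, and let $\ell$ be the
hyperplane class of $\PP(T)$. Let $\q\subseteq H^0(\I_L(2))$ be the second fundamental form at $x$,
that is, the space of quadratic terms of the elements of $R_1$ singular at $x$.

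\begin{remark}\label{rem known}
We shall use the following facts.
\begin{enumerate}[(a)]
\item\label{k lines} Since $n-3>n/2+1$, the Picard number of $X$ is one \cite{Wis}.
Since $2(n-3)>n+1$, it follows that $\Pic X=\ZZ H$ and, by Mori's theorem, that $X$ is covered by lines.
The lines through $x$ are free, so they have normal bundle $\O(1)^{m}\oplus\O^4$, where $m=n-5\geq4$.
Thus $L$ is smooth of dimension $m$ and codimension $4$.
It is irreducible because $2m\geq n-1$, and it is nondegenerate by \cite[Theorem~2.5]{Hwa}.
\item\label{k Gauss} The quadrics of $\q$ have no common singular point. Indeed, such a point would lie in the kernel
of the differential at $x$ of the Gauss map of $X$, and this map is finite \cite[Chapter~I]{Zak}.
\item\label{k Mok} If $L$ is the Segre variety $\PP^2\times\PP^2$ or $\PP^1\times\PP^4$, then $X$ is
$\GG(2,5)$ or $\GG(1,6)$, respectively \cite{Mok}. If $L$ is a hyperplane section of $\PP^1\times\PP^4$,
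then $X$ is the odd symplectic Grassmannian of lines in $\PP^6$, that is, a smooth hyperplane section of $\GG(1,6)$ \cite{HL}.
\item\label{k AC} If $\mathrm{ch}_2(X)=\alpha H^2$ with $\alpha\in\mathbb{Q}$, then $-K_L\equiv(\alpha+m/2)\,\ell$
\cite[Proposition~1.3]{AC}.
\end{enumerate}
\end{remark}

Let $C\subset X$ be the union of the lines through $x$. Its strict transform $\Lambda_0\subset\mathrm{Bl}_xX$
is a $\PP^1$-bundle over $L$, and meets the exceptional divisor $\PP(T)$ transversally along $L$.
Let $\widetilde X$ be the blow-up of $\mathrm{Bl}_xX$ along $\Lambda_0$, with exceptional divisor $\Lambda$,
and let $E\subset\widetilde X$ be the preimage of $\PP(T)$. Then $E=\mathrm{Bl}_L\PP(T)$, with exceptional
divisor $\Lambda_E=\Lambda\cap E$, and $E|_E=-\ell$.

By Remark~\ref{rem known}\eqref{k lines}, the normal bundle of $\Lambda_0$ restricts to $\O(-1)^4$ on each ruling.
Therefore $\Lambda\simeq\Lambda_0\times_L\Lambda_E$ is a $\PP^1$-bundle over $\Lambda_E$, and its fibres $\gamma$ satisfy
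\begin{equation}\label{eq gamma}
H\cdot\gamma=E\cdot\gamma=1,\qquad \Lambda\cdot\gamma=-1.
\end{equation}
The divisor $\Delta=E+\Lambda$ is supported on the preimage of $C$.
Let $\widehat R_k$ be the space of sections of $kH$ on the formal completion of $\widetilde X$ along $\Delta$.
Since $\widetilde X$ is smooth and $\Delta$ is connected, $\widehat R=\bigoplus_k\widehat R_k$ is a domain containing $R$.

Finally, regard $\PP(T)$ as the hyperplane $\{x_0=0\}$ of $\PP^n=\PP(\CC\oplus T)$.
Let $A_k$ be the space of forms of degree $2k$ on $\PP^n$ having multiplicity at least $k$ along $L$.
The last assertion of the next lemma is known; see \cite{IR,Rus}.

\begin{lemma}\label{lem leading}
If $\Sec L=\PP^{n-1}$, then $\dim R_k\leq\dim\widehat R_k\leq\dim A_k$ for all $k\geq0$, and $\dim\q=c$.
\end{lemma}
\begin{proof}
Let $0\neq\sigma\in\widehat R_k$ have order $j$ along $E$ and order $\mu$ along $\Lambda$.
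Then $\sigma$ induces nonzero sections of $kH-jE-\mu\Lambda$ on both $\Lambda$ and $E$.
The first one gives $\mu\geq j-k$, by \eqref{eq gamma}. The second one is therefore a nonzero form $f_j$
of degree $j$ on $\PP(T)$ with multiplicity at least $j-k$ along $L$.

If $j>2k$, then $2(j-k)>j$, so $f_j$ vanishes on all secant lines of $L$, which is impossible.
Hence $j\leq 2k$ and $x_0^{2k-j}f_j\in A_k$. Thus the graded space of $\widehat R_k$, for the
filtration by the order along $E$, embeds in $A_k$.
For $k=1$ we see that no nonzero element of $R_1$ has order at least three at $x$. So $\dim\q=\dim R_1-(n+1)=c$.
\end{proof}

\section{Manifolds of codimension four lying on six quadrics}\label{sec six}

\begin{proposition}\label{prop six}
Let $L\subset\PP^{m+4}$ be a smooth, irreducible, nondegenerate variety of dimension $m\geq4$.
Suppose that a subspace $\q\subseteq H^0(\I_L(2))$ has dimension at least $6$, and that its members have no common singular point.
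Then one of the following holds:
\begin{enumerate}[(i)]
\item\label{L Segre} $L$ is $\PP^2\times\PP^2$, $\PP^1\times\PP^4$, or a hyperplane section of $\PP^1\times\PP^4$;
\item\label{L minors} $L$ is defined, as a scheme, by the $2\times2$ minors of a $2\times4$ matrix of linear forms and one further quadric;
\item\label{L Pfaff} $L$ is defined, as a scheme, by the $4\times4$ Pfaffians of a skew-symmetric $5\times5$ matrix of linear forms and one further quadric.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $e\geq5$ be the degree and $g$ the sectional genus of $L$. Let $\Gamma\subset\PP^4$ be a general zero-dimensional
linear section. Its points are in linearly general position, so any nine of them impose independent conditions on quadrics.
The restriction $\q\to H^0(\I_\Gamma(2))$ is injective, since all the intermediate linear sections are nondegenerate.
For $e\geq9$ it is therefore bijective.

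\smallskip\noindent
\emph{Step 1: if $e\geq9$, then $\Gamma$ does not lie on a rational normal quartic.}
Otherwise the quadrics through $\Gamma$ cut out this curve. The base locus of $\q$ then has a nondegenerate
component of dimension $m+1\geq5$ and degree $4$. A variety of minimal degree whose dimension exceeds its degree
is a cone. All quadrics containing it are singular at the vertex, against the hypothesis.

By Castelnuovo's lemma \cite[Chapter~4, \S3]{GH}, eleven or more points in general position in $\PP^4$ that impose only nine
conditions on quadrics lie on a rational normal quartic. Hence $e\leq10$.

\smallskip\noindent
\emph{Step 2: the case $e=10$.}
Here $\Gamma$ has $h$-vector $(1,4,4,1)$ and the Cayley--Bacharach property, so it is arithmetically Gorenstein \cite{DGO}.
The graded Betti numbers of its coordinate ring thus satisfy $\beta_{1,j}=\beta_{3,7-j}$.
By the strong Castelnuovo lemma \cite[Theorem~3.c.6]{Gre}, $\beta_{3,4}\neq0$ only if $\Gamma$ lies on a rational normal quartic.
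So, by Step~1, the ideal of $\Gamma$ is generated by the restriction of $\q$.

Consequently, the coordinate ring of $L$ modulo $m+1$ general linear forms is the Artinian reduction of that of $\Gamma$.
Its length is $10=\deg L$. Hence $L$ is arithmetically Gorenstein and cut out by quadrics, and $-K_L=(m-2)\ell$.

A general threefold section of $L$ is then an anticanonically embedded Fano threefold of degree $10$.
The only Fano threefolds of degree $10$ and Picard number at least two are the blow-ups of $\PP^3$ along the intersection of two cubics \cite{MM}.
These are fibred in cubic surfaces, so they are not cut out by quadrics. Therefore $\Pic L=\ZZ\ell$.
A Fano manifold of coindex three and degree $10$ with this Picard group is the intersection of a cone over $\GG(1,4)$
with a linear space and a quadric (\cite{Muk}, \cite[Theorem~2.16]{DK}). This is case \eqref{L Pfaff}.

\smallskip\noindent
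\emph{Step 3: the case $e\leq9$.}
Castelnuovo's bound in $\PP^5$ gives
\begin{equation}\label{eq genus}
g\leq e-5\leq4.
\end{equation}
Hence $(K_L+(m-2)\ell)\,\ell^{m-1}=2g-2-e<0$. Since $m\geq4$, adjunction theory (\cite[\S11]{Fuj}, \cite[Chapter~7]{BS})
shows that $(L,\ell)$ is a del Pezzo manifold, a scroll over a curve, a quadric fibration over a curve,
or a scroll over a smooth surface, unless its reduction is $(\PP^4,\O(2))$.
The last possibility has $g=5$ and is excluded.
Let $M\subset\PP^8$ be a general four-dimensional linear section of $L$. The double point formula says that $c_4(\N_M)=e^2$.
When there is a fibration over a curve, $F$ denotes the class of a fibre.

\emph{Del Pezzo manifolds.} By Fujita's list \cite[\S8]{Fuj}, the only one with $m\geq4$ and $h^0(L,\ell)\geq m+5$ is $\PP^2\times\PP^2$.

\emph{Scrolls over a curve.} We have
\[
c(\N_M)=(1+\ell)^4(1+\ell+eF)(1+(2g-2)F),
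\]
and the double point formula becomes $(e-4)(e-5)=20g$.
So $(e,g)=(5,0)$, which gives case \eqref{L Segre}, or $(e,g)=(9,1)$.

In the second case $M=\PP(\E)$, with $\E$ very ample of rank $4$ and degree $9$ on an elliptic curve.
The bundle $\E$ is a direct sum of semistable bundles. A summand of rank $r$ and degree $k$ gives an irregular $r$-fold in $\PP^{k-1}$,
so $k>2r$ by the Barth--Larsen theorem \cite{Lar}.
For two semistable bundles of slope greater than $2$ on an elliptic curve, the multiplication map of global sections
is surjective \cite[Theorem~1]{But}. Thus $\Sym^2H^0(\E)\to H^0(\Sym^2\E)$ is surjective.
Both spaces have dimension $45$, so $M$ lies on no quadric, a contradiction.

\emph{Quadric fibrations.} Here $L$ is a divisor of class $2\ell+bF$ in $\PP(\E)$, where $\E$ is the direct image of $\O_L(1)$.
It is a globally generated bundle of rank $m+1$ and degree $a$ on a curve of genus $g_0$.
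We have $e=2a+b$ and $g=2g_0-1+e-a$. In particular, $a$ and $b$ are the same for $L$ and for $M$.

The discriminant of the fibration of $M$ has degree $2a+5b\geq0$, so $8a\leq5e$ and $a\leq5$.
On the other hand, \eqref{eq genus} gives $a\geq2g_0+4$. Hence $g_0=0$ and $a\geq4$. Now
\[
c(\N_M)=(1+\ell)^3(1+\ell+aF)(1-2F)(1+2\ell+bF),
\]
and $F\ell^3=2$ on $M$, so that $c_4(\N_M)=17e-2a-64$. The double point formula becomes
\[
(e-8)(e-9)+2(a-4)=0.
\]
Therefore $a=4$ and $e\in\{8,9\}$, and $\PP(\E)$ maps onto a rational normal scroll of degree $4$ in $\PP^{m+4}$ containing $L$.
Step~1 excludes $e=9$. If $e=8$, then $b=0$ and $L$ is a quadric section of this scroll, which is case \eqref{L minors}.

\emph{Scrolls over a surface.} Let $L=\PP(\E)$, with $\E$ ample of rank $m-1\geq3$ on a surface $S$, and put $B=\det\E$.
Then $B$ has degree at least $m-1$ on every rational curve. Moreover $B^2=e+c_2(\E)>e$ and $2g-2=(K_S+B)B$.
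From \eqref{eq genus} we obtain
\begin{equation}\label{eq B}
2g-2\leq 2e-12\leq \tfrac23\,e<\tfrac23\,B^2.
\end{equation}
So $K_S+\frac13B$ is not nef, and it is negative on an extremal rational curve.
This cannot be a $(-1)$-curve, so $S$ is $\PP^2$ or geometrically ruled.

If $S=\PP^2$, then $g\leq4$ gives $\deg B\leq4$. Thus $\E$ is uniform, of splitting type $(1,1,1)$, $(1,1,1,1)$ or $(2,1,1)$.
It follows (see \cite{Ele} for the last type) that $\E$ is $\O(1)^3$, $\O(1)^4$, $\O(2)\oplus\O(1)^2$ or $\T_{\PP^2}\oplus\O(1)$.
These have $e=6,10,11,10$, so $L=\PP^2\times\PP^2$.

Suppose that $S$ is ruled over a curve of genus $g_0$, and let $a\geq3$ be the degree of $B$ on the fibres. Then
\[
2g-2=(1-1/a)B^2+a(2g_0-2),
\]
and \eqref{eq B} forces $g_0=0$. If $C_0$ is a minimal section, then $B^2=a(2B\cdot C_0-aC_0^2)\geq6a$, whence $2g-2\geq4a-6\geq6$.
As $g\leq4$, equality holds everywhere. So $S=\PP^1\times\PP^1$, $B=\O(3,3)$, and $\E$ has rank three.
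Then $\E(-1,-1)$ is trivial on the lines of both rulings, hence trivial. This gives $e=12$, a contradiction.
\end{proof}

\section{Fano manifolds of small codimension}\label{sec small}

In this section we assume $c\leq n-4$, but not $n\geq9$.
By the Barth--Larsen theorem \cite{Lar}, $H^2(X,\ZZ)=\ZZ H$ and $H^4(X,\ZZ)=\ZZ H^2$.
So the threefold section $Y$ has $c_2(Y)=tH^2$ for an integer $t$.
From \eqref{eq RR} and the normal sequences we get
\begin{gather}
d\,(t+2)=12(c+4),\label{eq dt}\\
\mathrm{ch}_2(X)=\Big(\frac{n-3}{2}-t\Big)H^2,\quad
c_1(\N_X)=(c+4)H,\quad
c_2(\N_X)=\Big(\binom{c+4}{2}-t\Big)H^2.\label{eq chern}
\end{gather}
The passage from high rank to regular sequences in the next lemma is a simple instance of the results of Ananyan and Hochster \cite{AH}.

\begin{lemma}\label{lem rank}
Every quadric containing $X$ has rank at least $7$.
Any $k\leq4$ independent quadrics containing $X$ form a regular sequence, and for $k=2$ they define an integral scheme.
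\end{lemma}
\begin{proof}
Every subvariety of $X$ of codimension one or two has degree divisible by $d$.
Let $l_1,l_2,l_3$ be independent linear forms. The ring $R/(l_1)$ is Cohen--Macaulay of degree $d$, so it is a domain.
For the same reason $R/(l_1,l_2)$ is a domain. Hence $l_1,l_2,l_3$ is a regular sequence in $R$.

A quadratic form of rank at most $6$ can be written as $\sum_{i=1}^3l_im_i$, with $l_1,l_2,l_3$ independent.
If it vanishes on $X$, the exactness of the Koszul complex gives $m_i=\sum_ja_{ij}l_j$ for a skew-symmetric matrix of scalars $(a_{ij})$.
The form is then zero.

The Jacobian matrix of $k$ independent quadrics through $X$ drops rank only on the union of the vertices of their linear combinations.
This union has codimension at least $7-(k-1)=8-k\geq k$. It would contain any component of the base locus of codimension less than $k$,
so there is no such component. For $k=2$ the base locus is a connected complete intersection which is regular in codimension one,
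hence integral.
\end{proof}

\begin{proposition}\label{prop small}
Assume $c\leq\min\{5,n-4\}$, and assume $t\geq3$ if $c\geq4$. Then $X$ is a complete intersection.
\end{proposition}
\begin{proof}
There is nothing to prove for $c=1$. We use \eqref{eq dt}, the bound $d\geq3c+2$, and the self-intersection formula $c_c(\N_X)=dH^c$.

\smallskip\noindent
\emph{Case $c=2$.} We have $15-t=d$, so $d(17-d)=72$ and $d\in\{8,9\}$.
A quadric of rank at least five has a factorial coordinate ring. So if $X$ lies on a quadric, it is a complete intersection.
Otherwise \eqref{eq forms} shows that $d=9$ and that $X$ lies on two independent cubics.
They are irreducible, and their intersection is $X$.

\smallskip\noindent
\emph{Case $c=3$.} Here $d\in\{12,14,21,28,42,84\}$ and $n\geq7$.
The bundle $\N_X(-1)$ has Chern classes $4H$, $(10-t)H^2$ and $(d+t-15)H^3$. Define integers $s_j$ by
\[
\sum_j s_jz^j=\big(1-4z+(10-t)z^2-(d+t-15)z^3\big)^{-1}.
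\]
The numbers $ds_0,\ldots,ds_n$ are the multidegrees of the conormal variety $\PP(\N_X(-1))$, which is an irreducible subvariety
of a product of two projective spaces. So they form a nonnegative log-concave sequence without internal zeros \cite[Theorem~21]{Huh}.
This fails in all the following cases:
\[
\begin{array}{lll}
d & t & s_0,s_1,\ldots\\ \hline
14 & 4 & 1,\,4,\,10,\,19,\,28,\,28,\,1,\,-80\\
21 & 2 & 1,\,4,\,8,\,8,\,0,\,0,\,64\\
28 & 1 & 1,\,4,\,7,\,6,\,17\\
42 & 0 & 1,\,4,\,6,\,11\\
84 & -1 & 1,\,4,\,5,\,44
\end{array}
\]
Hence $d=12$. By \eqref{eq forms}, $X$ lies on two independent quadrics and on at least $2(n+4)+1$ independent cubics.
One of these cubics is not in the ideal of the two quadrics.
By Lemma~\ref{lem rank}, the three forms define a complete intersection of degree $12$, which must be $X$.

\smallskip\noindent
\emph{Case $c=4$.} The only solution is $(d,t)=(16,4)$. By \eqref{eq forms}, $X$ lies on four independent quadrics,
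and by Lemma~\ref{lem rank} it is their complete intersection.

\smallskip\noindent
\emph{Case $c=5$.} The only solution is $(d,t)=(18,4)$, and then $h^0(\I_X(2))\geq9$.
The conormal space of $X$ at a general point $x$ has dimension five, so four independent quadrics through $X$ are singular at $x$.
They contain the cone over $X$ with vertex $x$. This cone has codimension $4$ and degree $17$,
because the projection of $X$ from $x$ is birational onto its image.
But by Lemma~\ref{lem rank} the four quadrics define a scheme of codimension $4$ and degree $16$. So this case does not occur.
\end{proof}

\section{Degeneration to the image of a quadratic transformation}\label{sec deg}

In this section we assume that $n\geq9$, $c\geq6$, $\Sec L=\PP^{n-1}$, and that $L$ is as in case \eqref{L minors}
or \eqref{L Pfaff} of Proposition~\ref{prop six}. We treat the two cases together, with the following notation:
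\[
\begin{array}{llllll}
\text{Case} & W & p_1,\ldots,p_s & s & \Sigma & \deg\Sigma\\ \hline
\text{\eqref{L minors}} & \CC^2\otimes\CC^4 & 2\times2\text{ minors} & 6 & \GG(1,5)\subset\PP^{14} & 14\\
\text{\eqref{L Pfaff}} & \bigwedge^2\CC^5 & 4\times4\text{ Pfaffians} & 5 & \Sp\subset\PP^{15} & 12
\end{array}
\]
The quadrics $p=(p_1,\ldots,p_s)$ define a smooth subvariety of codimension three in $\PP(W)$,
and their syzygies are generated by linear ones. Put $V=\CC\oplus W\oplus\CC^s$.
It is classical that $\Sigma\subset\PP(V)$ is the closure of the set of points $(1,w,p(w))$; see \cite{LM}.
The variety $\Sigma$ is arithmetically Cohen--Macaulay of codimension $s$, and its ideal is generated by quadrics.

By assumption, $L$ is defined by $p_1\circ\varphi,\ldots,p_s\circ\varphi$ and a quadric $q$, for some linear map $\varphi:T\to W$.
As $L$ is smooth of codimension four, it does not meet $\PP(\ker\varphi)$. Hence $\dim\ker\varphi\leq1$, and
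$\kappa=\dim\operatorname{coker}\varphi$ satisfies $\kappa\leq 10-(n-1)\leq2$.

Put $U=\CC\oplus T\oplus\CC^s\oplus\CC$, with coordinates $(x_0,u,y,z)$.
For a linear map $\Phi:U\to V$ and a quadratic form $Q$ on $U$, let $Z_{\Phi,Q}\subset\PP(U)$ be the scheme
defined by $Q$ and by the pull-backs of the equations of $\Sigma$.
Its affine cone is cut out by $\dim V$ linear forms and one quadric in the product of $U$ with the affine cone over $\Sigma$.
So all components of $Z_{\Phi,Q}$ have dimension at least $n$.
If $\dim Z_{\Phi,Q}=n$, these equations form a regular sequence. The affine cone is then Cohen--Macaulay,
of degree $2\deg\Sigma$, and its Hilbert function does not depend on $(\Phi,Q)$. We set
\[
Z=Z_{\Phi_0,Q_0},\qquad \Phi_0(x_0,u,y,z)=(x_0,\varphi(u),y),\qquad Q_0=x_0z-q(u).
\]
The next lemma says that $Z$ is the Euler-symmetric variety attached to the quadrics through $L$, in the sense of Fu and Hwang \cite{FH20}.
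The transformations of this kind with smooth image are classified in \cite{FH18}, but here the image may be singular.

\begin{lemma}\label{lem Z}
The scheme $Z$ is a projectively normal variety of dimension $n$. It is the image of the birational transformation
\[
\PP^n\dashrightarrow Z,\qquad (x_0,u)\mapsto\big(x_0^2,\ x_0u,\ p(\varphi(u)),\ q(u)\big),
\]
whose base scheme is $L$. Moreover $H^0(Z,\O_Z(k))=A_k$ for $k\geq0$, and $p_1\circ\varphi,\ldots,p_s\circ\varphi,q$ is a basis of $H^0(\PP(T),\I_L(2))$.
\end{lemma}
\begin{proof}
Among the equations of $Z$ are
\begin{equation}\label{eq Z}
x_0y_i-p_i(\varphi(u)),\qquad x_0z-q(u),\qquad \textstyle\sum_i a_i(\varphi(u))\,y_i,
\end{equation}
where $(a_1,\ldots,a_s)$ runs over the linear syzygies of $p$. The open set $Z\cap\{x_0\neq0\}$ is the graph of $(p\circ\varphi,q)$,
so it is isomorphic to $T$.

Consider a point of $Z$ with $x_0=0$ and $u\neq0$. Then $[u]\in L$, and $w=\varphi(u)\neq0$.
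At this point the differentials of the first two groups of equations in \eqref{eq Z} involve only $dx_0$ and $du$,
and they have rank $4$ in $du$, since $L$ is smooth.
The ideal $(p_1,\ldots,p_s)$ has three minimal generators locally at $w$, so its syzygy matrix has rank $s-3$ there.
The differentials of the third group therefore have rank $s-3$ in $dy$.
Altogether the rank is at least $s+1$, even modulo $dx_0$.
Hence $Z$ is smooth of dimension $n$ at this point, and it is not locally contained in $\{x_0=0\}$.

The remaining points of $Z$ lie in $\{x_0=u=0\}=\PP^s$, and $s\leq n-3$.
So $Z$ is irreducible of dimension $n$ and regular in codimension one. Its affine cone is Cohen--Macaulay, hence normal.
The transformation in the statement is resolved by the blow-up of $\PP^n$ along $L$, which maps birationally onto $Z$.
By normality, $H^0(Z,\O_Z(k))=A_k$. For $k=1$ this gives $U^*=A_1$, which implies the last assertion.
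\end{proof}

We now show that every quadric through $L$ belongs to the second fundamental form.
We first construct a formal section, and then prove that it is algebraic by comparing orders of growth,
in the manner of \cite[\S6]{Har}.

\begin{lemma}\label{lem lift}
We have $\q=H^0(\I_L(2))$, and so $c=s+1$.
\end{lemma}
\begin{proof}
For $j\geq2$ put $M_j=H-jE-(j-1)\Lambda$ on $\widetilde X$, so that $M_{j+1}=M_j-\Delta$.
By \eqref{eq gamma}, $(M_j-E)\cdot\gamma=-1$, so the first term of the exact sequence
\[
0\to\O_\Lambda(M_j-E)\to\O_\Delta(M_j)\to\O_E(M_j)\to0
\]
has no cohomology. Setting $D=2\ell-\Lambda_E$, we get
\begin{equation}\label{eq Mj}
H^i(\Delta,M_j)=H^i\big(E,(j-1)D-(j-2)\ell\big).
\end{equation}
In particular $H^0(\Delta,M_2)=H^0(\I_L(2))$.

The system $|D|$ defines a morphism $f:E\to\PP^s$. The class $\ell$ is $f$-ample, because $E$ embeds in $\PP(T)\times\PP^s$.
For $j\geq3$ and $i=1$, the group \eqref{eq Mj} is dual to
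\[
H^{n-2}\big(E,K_E+(j-2)\ell-(j-1)D\big).
\]
This line bundle has no higher direct images under $f$, by relative Kodaira vanishing. As $n-2>s$, the group is zero.
Thus $H^1(\Delta,M_j)=0$ for all $j\geq3$, and every section of $M_2$ on $\Delta$ extends successively to all
the infinitesimal neighbourhoods of $\Delta$. In other words, every quadric through $L$ is the leading form along $E$
of some $\sigma\in\widehat R_1$.

It remains to prove that $\sigma\in R_1$. If $R\cap\sigma R=0$, then $R_k\oplus\sigma R_{k-1}\subseteq\widehat R_k$ for all $k$.
Letting $k\to\infty$ in Lemmas~\ref{lem leading} and \ref{lem Z}, we would get $2d\leq\deg Z\leq28$.
But $d\geq3c+2\geq20$. So $a\sigma=b$ for some nonzero homogeneous $a,b\in R$.

By the faithful flatness of completion, the rational section $b/a$ of $H$ is regular at every point of $\Delta$.
Its polar divisor on $X$ is therefore disjoint from $C$. Since $\Pic X=\ZZ H$, every nonzero effective divisor meets $C$.
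Hence $\sigma=b/a\in R_1$.
\end{proof}

The next lemma follows a familiar pattern for sections of rigid Cohen--Macaulay cones; compare \cite{Her}.

\begin{lemma}\label{lem open}
The $n$-dimensional schemes $Z_{\Phi,Q}$ fill a neighbourhood of $[Z]$ in the Hilbert scheme of $\PP(U)$.
\end{lemma}
\begin{proof}
These schemes form a flat family over an open subset of the vector space $\operatorname{Hom}(U,V)\oplus\Sym^2U^*$.
It suffices to show that the differential at $(\Phi_0,Q_0)$ of the classifying morphism is onto $H^0(Z,\N_Z)$.
Indeed, as its source is smooth, the morphism is then smooth at this point, and hence open near it.

Let $Z^\circ=Z\setminus\PP(\ker\Phi_0)$, and let $\pi:Z^\circ\to\Sigma$ be induced by $\Phi_0$.
The complement of $Z^\circ$ has dimension at most one. So $H^0(Z,\N_Z)$ injects into $H^0(Z^\circ,\N_Z)$, and
all sections of $\O_{Z^\circ}(k)$ come from forms on $U$, by Lemma~\ref{lem Z}.
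Along $Z^\circ$, the pull-backs of $s$ local equations of $\Sigma$, together with $Q_0$, form a regular sequence defining $Z$. Thus
\[
\N_Z|_{Z^\circ}=\pi^*\N_\Sigma\oplus\O_{Z^\circ}(2).
\]
The sections of the second summand are obtained by varying $Q$. For the first summand we use the exact sequences on $\Sigma$
\[
0\to\F\to V\otimes\O_\Sigma(1)\to\N_\Sigma\to0,\qquad 0\to\O_\Sigma\to\F\to\T_\Sigma\to0.
\]
Varying $\Phi$ gives the image of $H^0(Z^\circ,V\otimes\O(1))$ in $H^0(Z^\circ,\pi^*\N_\Sigma)$.
So it is enough to prove that $H^1(Z^\circ,\pi^*\F)=0$.

We apply Bott's theorem to $\T_\Sigma(\nu)$. Its highest weight plus $\rho$ is
\[
(\nu+6,\ \nu+4,\ 3,\ 2,\ 1,\ -1)\ \text{ on }\GG(1,5),\qquad
(5,4,2,1,0)+\tfrac{\nu}{2}(1,1,1,1,1)\ \text{ on }\Sp.
\]
The only intermediate cohomology is thus $H^7(\T_\Sigma(-6))$ in the first case and $H^9(\T_\Sigma(-8))$ in the second.
The line bundles $\O_\Sigma(\nu)$ have none. Therefore
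\begin{equation}\label{eq Bott}
H^i(\Sigma,\F(\nu))=0\quad\text{for }1\leq i\leq4\text{ and all }\nu\in\ZZ.
\end{equation}
Embed $U$ in $V\oplus\ker\Phi_0$, with first component $\Phi_0$. Its image has codimension $\kappa$.
Then $Z^\circ$ becomes the zero scheme of a regular section of $\O(1)^\kappa\oplus\O(2)$ on the total space
$\mathcal V$ of $\O_\Sigma(1)\otimes\ker\Phi_0$.
The projection $\mathcal V\to\Sigma$ is affine, and the direct image of $\O_{\mathcal V}$ is a sum of line bundles $\O_\Sigma(-k)$.
So \eqref{eq Bott} also holds for the pull-back of $\F$ to $\mathcal V$.
The Koszul resolution of $\O_{Z^\circ}$ has length $\kappa+1\leq3$, and we conclude that $H^1(Z^\circ,\pi^*\F)=0$.
\end{proof}

\begin{proposition}\label{prop spinor}
Under the assumptions of this section, case \eqref{L minors} does not occur.
In case \eqref{L Pfaff} we have $n\leq10$, and $X$ is the intersection of $C\Sp$ with a $\PP^{n+6}$ and a quadric.
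\end{proposition}
\begin{proof}
By Lemma~\ref{lem lift}, we can identify $\PP^{n+c}$ with $\PP(U)$ in such a way that $X$ is parametrized near $x$ by
\[
u\mapsto\big(1,\ u,\ p(\varphi(u))+O(|u|^3),\ q(u)+O(|u|^3)\big).
\]
Let $g_\varepsilon(x_0,u,y,z)=(x_0,\varepsilon^{-1}u,\varepsilon^{-2}y,\varepsilon^{-2}z)$, and let $X_0$ be the flat limit
of $g_\varepsilon X$ as $\varepsilon\to0$. It contains all the points $(1,u,p(\varphi(u)),q(u))$, so it contains $Z$.
By Lemmas~\ref{lem leading} and \ref{lem Z}, we have $\chi(\O_{X_0}(k))=\dim R_k\leq\chi(\O_Z(k))$ for $k\gg0$. Hence $X_0=Z$.

By Lemma~\ref{lem open}, $X$ is projectively equivalent to some $Z_{\Phi,Q}$.
If $\dim\ker\Phi\geq2$, then $Q$ vanishes at a point of $\PP(\ker\Phi)$. This point lies on $Z_{\Phi,Q}$, and all the defining equations
other than $Q$ are singular there. This contradicts the smoothness of $X$.
So $\dim\ker\Phi\leq1$, and
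\[
n+s+2=\dim U\leq\dim V+1.
\]
In case \eqref{L minors} this gives $n\leq8$, which is excluded. In case \eqref{L Pfaff} it gives $n\leq10$.
Moreover, $\Phi$ lifts to an embedding of $U$ in $V\oplus\CC$, and then $X=C\Sp\cap\PP(U)\cap\{Q=0\}$.
\end{proof}

\section{The classification and its consequences}\label{sec proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Suppose first that $\Sec L\neq\PP^{m+4}$. Zak's theorem on linear normality gives $m+4\geq\frac32m+2$.
So $m=4$ and $L$ is a Severi variety, namely $\PP^2\times\PP^2$ \cite[Chapters~II and~IV]{Zak}.
Then $X=\GG(2,5)$, by Remark~\ref{rem known}\eqref{k Mok}.
From now on we assume $\Sec L=\PP^{m+4}$, so that $\dim\q=c$ by Lemma~\ref{lem leading}.

If $c\geq6$, then Proposition~\ref{prop six} applies, by Remark~\ref{rem known}\eqref{k Gauss}.
In case \eqref{L Segre} we conclude by Remark~\ref{rem known}\eqref{k Mok}, and in the other two cases by Proposition~\ref{prop spinor}.

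If $c\leq5$, then $c\leq n-4$, and the integer $t$ of Section~\ref{sec small} is defined.
By \eqref{eq chern} and Remark~\ref{rem known}\eqref{k AC},
\[
-K_L\equiv(m+1-t)\,\ell.
\]
If $t\leq2$, then $(L,\ell)$ is a linear space, a quadric or a del Pezzo manifold \cite{KO,Fuj}.
As $L$ spans $\PP^{m+4}$ and $m\geq4$, it must be $\PP^2\times\PP^2$, against our assumption on $\Sec L$.
Hence $t\geq3$, and $X$ is a complete intersection by Proposition~\ref{prop small}.
Its degrees $d_i\geq2$ satisfy $\sum(d_i-1)=4$, which gives the five types in the statement.

Conversely, $\GG(1,6)$ has dimension $10$ and index $7$, and $\GG(2,5)$ has dimension $9$ and index $6$.
The cone $C\Sp$ has dimension $11$ and anticanonical class $9H$, and a general quadric misses its vertex.
So all the types exist, by Bertini's theorem and the adjunction formula.
\end{proof}

\begin{table}[htbp]
\centering
\begin{tabular}{lllll}
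\hline
 & $n$ & $c$ & $d$ & Structure of $X$\\
\hline
I & $\geq9$ & $1$ & $5$ & Quintic hypersurface\\
II & $\geq9$ & $2$ & $8$ & Complete intersection of type $(2,4)$\\
III & $\geq9$ & $2$ & $9$ & Complete intersection of type $(3,3)$\\
IV & $\geq9$ & $3$ & $12$ & Complete intersection of type $(2,2,3)$\\
V & $\geq9$ & $4$ & $16$ & Complete intersection of type $(2,2,2,2)$\\
VI & $10$ & $6$ & $24$ & Quadric section of $C\Sp$ (a double cover of $\Sp$)\\
VII & $9$ & $6$ & $24$ & Section of $C\Sp$ by a quadric and a hyperplane\\
VIII & $10$ & $10$ & $42$ & $\GG(1,6)$\\
IX & $9$ & $10$ & $42$ & Hyperplane section of $\GG(1,6)$\\
X & $9$ & $10$ & $42$ & $\GG(2,5)$\\
\hline
\end{tabular}
\caption{The linearly normal manifolds $X\subset\PP^{n+c}$ of dimension $n\geq9$ and degree $d$ with $-K_X=(n-3)H$.}
\label{table main}
\end{table}

\begin{proof}[Proof of Corollary~\ref{cor main}]
\eqref{cor H} By Zak's theorem, $X$ is linearly normal. If $n\geq9$, we apply Theorem~\ref{thm main}:
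types VI--X have $n\leq 2c$. If $n\leq8$, then $c\leq3$. For $c=3$ we have $n\geq7$, and Proposition~\ref{prop small} applies.
For $c=2$ we have $n\geq5$, and a Fano manifold of codimension two and dimension at least four is a complete intersection \cite{BC}.

\eqref{cor ext} Let $X$ be the extension and $n\geq11$ its dimension. The Lefschetz theorem and the adjunction formula give $-K_X=(n-3)H$.
By Theorem~\ref{thm main}, $|H|$ embeds $X$ as a complete intersection of codimension at most four.
By Zak's theorem, this model has no isomorphic projection to a smaller projective space.
So $X$ is a complete intersection in its given embedding, and so is its threefold section.
\end{proof}

\begin{remark}\label{rem eight}
The bound $11$ in Corollary~\ref{cor main}\eqref{cor ext} is sharp, by types VI and VIII.
In dimension eight there are manifolds of coindex four that are not linear sections of those in Table~\ref{table main}.
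Examples are $\PP^4\times\PP^4$, of degree $70$, and the double cover of $\GG(1,5)$ branched along a quadric section, of degree $28$.
The latter is the eight-dimensional analogue of case \eqref{L minors}, which is excluded for $n\geq9$ only by the
singular points found in the proof of Proposition~\ref{prop spinor}.
\end{remark}

\end{document}
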